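\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Counting Steiner systems in Dirac hypergraphs}
\author{Claude}
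\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a $k$-uniform hypergraph on $n$ vertices, and let $\Phi_r(G)$ be the number of Steiner systems $S(r,k,n)$ whose blocks are edges of $G$. For all $1\le r\le d<k$ we prove that, once the minimum $d$-degree of $G$ is above the threshold for containing one such system, $\log\Phi_r(G)=h_r(G)-\big(\binom kr-1\big)m+o(m)$. Here $m$ is the number of blocks and $h_r(G)$ is the largest entropy of a fractional Steiner system of $G$. If $d\ge rk/(r+1)$, then relative minimum $d$-degree $\delta>1-2^{-r}$ forces $G$ to contain at least a $(\delta-o(1))^m$ proportion of all Steiner systems. Both this proportion and the constant $1-2^{-r}$ are best possible. We also show that, for every $d$, the existence threshold is the larger of $1-2^{-r}$ and its fractional relaxation.
\end{abstract}

\maketitle

\section{Introduction}

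Dirac~\cite{Dirac} proved that an $n$-vertex graph of minimum degree at least $n/2$ has a Hamilton cycle, and hence a perfect matching if $n$ is even. Cuckler and Kahn~\cite{CK1,CK2} determined the number of these subgraphs up to a factor $\exp(o(n))$, in terms of the largest entropy of a perfect fractional matching. They deduced that, for a given minimum degree, the random graph has essentially the fewest.

Both statements have been extended to $k$-uniform hypergraphs ($k$-graphs). Call $G$ an \emph{$(n,k,d,\delta)$-graph} if it is a $k$-graph on $n$ vertices in which every set of $d$ vertices lies in at least $\delta\binom{n-d}{k-d}$ edges. Let $\Phi(G)$ be the number of perfect matchings of $G$, and let $h(G)$ be the maximum of $\sum_e\bx_e\log(1/\bx_e)$ over its perfect fractional matchings $\bx$. All logarithms are natural. Kwan, Safavi and Wang proved the following.

\begin{theorem}[\cite{KSW}]\label{thm:KSW}
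Let $1\le d<k$, let $\delta$ be larger than the $d$-degree threshold for perfect matchings, and let $G$ be an $(n,k,d,\delta)$-graph with $k\mid n$. Then $\log\Phi(G)=h(G)-\frac{k-1}{k}n+o(n)$. If $d\ge k/2$, in which case the threshold is $1/2$, then $\Phi(G)\ge(\delta-o(1))^{n/k}\,\Phi(K_n^{(k)})$.
\end{theorem}

Joos and Xie~\cite{JX} obtained an entropy lower bound for tight Hamilton cycles. It shows that minimum $(k-1)$-degree $\delta n$ with $\delta>1/2$ forces $(\delta-o(1))^nn!$ of them, as conjectured by Ferber, Hardiman and Mond~\cite{FHM}.

These results concern structures that span the vertices. Their counterparts in higher dimension are designs. For $1\le r<k$, a \emph{Steiner system} of $G$ is a set of edges, called \emph{blocks}, such that every $r$-set of vertices lies in exactly one block. We write $\Phi_r(G)$ for the number of Steiner systems of $G$, so that $\Phi_1=\Phi$. Throughout,
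$$\kappa=\binom kr,\qquad D=\binom{n-r}{k-r},\qquad m=\frac1\kappa\binom nr=\frac1D\binom nk .$$
A Steiner system has $m$ blocks. It can exist only if $n$ is \emph{admissible}, meaning that $\binom{k-i}{r-i}$ divides $\binom{n-i}{r-i}$ for all $0\le i<r$. Keevash proved that this suffices when $G$ is complete and $n$ is large, and he also counted the systems. The upper bound in his result uses the entropy method of Linial and Luria~\cite{LL}.

\begin{theorem}[\cite{Kee1,Kee2}]\label{thm:Keevash}
For admissible $n$ we have $\log\Phi_r(K_n^{(k)})=m\log D-(\kappa-1)m+o(m)$.
\end{theorem}

The Dirac problem for designs was raised by Lee~\cite{Lee}. He showed that a $3$-graph of large admissible order $n$ and minimum codegree $0.88n$ contains a Steiner triple system, and conjectured that the right constant is $3/4$. Zheng~\cite{Zheng} improved Lee's constant. Delcourt, Lesgourgues and Postle~\cite{DLP} recently studied the problem in the wider setting of $2$-dimensional complexes. These papers deal with the case $(k,r)=(3,2)$.

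In this paper we extend both parts of Theorem~\ref{thm:KSW} to Steiner systems with arbitrary parameters. A \emph{fractional Steiner system} of $G$ is a function $\bx:E(G)\to\bR_{\ge0}$ with $\sum_{e\supseteq f}\bx_e=1$ for every $r$-set $f$. We put
$$h(\bx)=\sum_{e}\bx_e\log\frac1{\bx_e},\qquad h_r(G)=\max\{h(\bx):\bx\text{ is a fractional Steiner system of }G\}.$$
For $r\le d<k$, let $\theta_d(k,r)$ be the infimum of all $\delta$ such that, for large admissible $n$, every $(n,k,d,\delta)$-graph has a Steiner system. Define $\theta^*_d(k,r)$ in the same way for fractional Steiner systems. Our first theorem holds whenever the degree condition guarantees existence, even where the value of the threshold is unknown.

\begin{theorem}\label{thm:entropy}
Let $1\le r\le d<k$ and $\delta>\theta_d(k,r)$. If $n$ is admissible and $G$ is an $(n,k,d,\delta)$-graph, then
$$\log\Phi_r(G)=h_r(G)-(\kappa-1)m+o(m).$$\end{theorem}

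The second theorem gives the minimum number of Steiner systems explicitly.

\begin{theorem}\label{thm:count}
Let $r\ge1$, $\frac{r}{r+1}k\le d<k$ and $1-2^{-r}<\delta<1$, and put $c=1-2^r(1-\delta)>0$. If $n$ is admissible and $G$ is an $(n,k,d,\delta)$-graph with $\alpha\binom nk$ edges, then
$$\big(\delta+c(\alpha-\delta)-o(1)\big)^m\le\frac{\Phi_r(G)}{\Phi_r(K_n^{(k)})}\le(\alpha+o(1))^m .$$
In particular, $\Phi_r(G)\ge(\delta-o(1))^m\,\Phi_r(K_n^{(k)})$.
\end{theorem}

So the last bound is attained exactly when $\alpha=\delta+o(1)$, for instance by the binomial random $k$-graph. As an example, a $3$-graph of admissible order $n$ and minimum codegree $\delta n$ with $\delta>3/4$ contains at least $\big((\delta-o(1))n/\mathrm e^2\big)^{n^2/6}$ Steiner triple systems. This is a counting version of the asymptotic form of Lee's conjecture. For $r=1$, Theorems~\ref{thm:entropy} and~\ref{thm:count} contain Theorem~\ref{thm:KSW} in its full range. For complete $G$, Theorem~\ref{thm:entropy} is Theorem~\ref{thm:Keevash}.

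The proof also describes the threshold for every $d$. In particular, it shows that the hypothesis on $\delta$ in Theorem~\ref{thm:count} cannot be weakened. For $r=1$ the two assertions below are due to Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov~\cite{AFHRRS} and to Pikhurko~\cite{Pik}.

\begin{theorem}\label{thm:threshold}
For all $1\le r\le d<k$ we have $\theta_d(k,r)=\max\{1-2^{-r},\theta_d^*(k,r)\}$. If $d\ge\frac r{r+1}k$, then $\theta_d(k,r)=1-2^{-r}$.
\end{theorem}

Apart from standard tools, the only result we import is the omni-absorber theorem of Delcourt and Postle~\cite{DP}, stated as Theorem~\ref{thm:omni}.

Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} collects definitions and basic facts. In Section~\ref{sec:boosters} we construct gadgets that allow any $k$-set to be used like an edge. Section~\ref{sec:entropy} bounds $h_r(G)$ from below, and Section~\ref{sec:normal} shows that $h_r(G)$ is nearly attained by evenly spread weights. Section~\ref{sec:random} analyses a random packing guided by such weights. The main theorems are proved in Section~\ref{sec:counting}.

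\section{Proof overview}\label{sec:overview}

For the lower bound in Theorem~\ref{thm:entropy}, we first set aside a sparse absorbing family of $r$-sets. We cover almost all other $r$-sets by choosing blocks one at a time, with probabilities proportional to a fractional Steiner system $\bx$. This process has at least $\exp(h(\bx)-(\kappa-1)m-o(m))$ outcomes, and the absorber completes each of them. The upper bound comes from the entropy method. Three points need new arguments.

First, the absorber of Delcourt and Postle uses $k$-sets that need not be edges of $G$. We replace each of them by a bounded configuration of edges, called a booster. Boosters are built by induction on $r$. Each step passes to the common link of two vertices, which doubles the density of non-edges. This is why they exist as soon as $\delta>1-2^{-r}$.

Second, the process needs all weights $\bx_e$ to be of order $1/D$, and the maximiser of $h$ may not have this property. We maximise $h$ subject to a cap on the weights. By truncating the Lagrange multipliers at a well chosen scale, we show that the cap costs little entropy.

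Third, Theorem~\ref{thm:count} needs a sharp lower bound on $h_r(G)$. This reduces to finding a function of $r+1$ variables with prescribed averages in each variable, small both in $L^2$ and in $L^\infty$. Orthogonal projection is best in $L^2$, but in $L^\infty$ it loses a factor $2^{r+1}-1$, which would give only about half of the range of $\delta$. We find a nonlinear solution that loses only $2^r$, using a convex function that is quadratic near zero and linear at infinity.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, $a_+=\max\{a,0\}$ and $a_-=(-a)_+$. The expression $a=b\pm c$ means $|a-b|\le c$. Asymptotic statements refer to $n\to\infty$ and are uniform in $G$. Implicit constants may depend on $k$, $\delta$ and other fixed parameters.

We identify a hypergraph with its edge set, and a family of sets with its indicator function. The vertex set of $G$ is $V$. For a function $x$ on sets of vertices and an $r$-set $f$, let
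$$\partial_rx(f)=\sum_{e\supseteq f}x_e,$$
and write $\partial=\partial_r$ when $r$ is clear. A family $\cB$ of $k$-sets is a \emph{packing} if $\partial\cB\le1$, and then $\partial\cB$ is an $r$-graph.

Let $\Gamma$ be an $r$-graph. Its \emph{maximum degree} $\Delta(\Gamma)$ is the largest number of edges through an $(r-1)$-set. A \emph{clique} of $\Gamma$ is a $k$-set all of whose $r$-subsets lie in $\Gamma$. We call $\Gamma$ \emph{divisible} if, for each $0\le i<r$, the number of edges through every $i$-set is a multiple of $\binom{k-i}{r-i}$. If $\cB$ is a packing, then $\partial\cB$ is divisible.

\subsection{Dirac hypergraphs}
By double counting, an $(n,k,d,\delta)$-graph is also an $(n,k,d',\delta)$-graph for all $0\le d'\le d$. The next construction is Lee's~\cite{Lee} when $(k,r)=(3,2)$. Wagner and Wild~\cite{WW} used zero sums in $\bF_2^r$ in the same way to bound coboundary expansion.

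\begin{prop}\label{prop:parity}
For $1\le r\le d<k$ we have $\theta_d(k,r)\ge1-2^{-r}$.
\end{prop}

\begin{proof}
For a labelling $a:V\to\bF_2^r$, let $G_a$ consist of the $k$-sets whose labels have nonzero sum. If every label is used $2^{-r}n\pm O(1)$ times, then $G_a$ is an $(n,k,k-1,1-2^{-r}-o(1))$-graph.

Let $\cD$ be any Steiner system on $V$. Modulo $2$, the number of its blocks outside $G_a$ is
$$P(a)=\sum_{B\in\cD}\prod_{j=1}^r\Big(1+\sum_{v\in B}a_j(v)\Big).$$
This is a multilinear polynomial of degree at most $r$ in the bits $a_j(v)$. The coefficient of a monomial involving $i$ distinct vertices is the number of blocks containing them, namely $\binom{n-i}{r-i}/\binom{k-i}{r-i}$. So $P$ does not depend on $\cD$, and for distinct $v_1,\dots,v_r$ the coefficient of $a_1(v_1)\cdots a_r(v_r)$ is $1$.

Start with a balanced labelling and sum $P$ over the $2^r$ values of these $r$ bits. The sum is $1$, so $P(a)=1$ for one of these labellings. Then $G_a$ has no Steiner system.
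\end{proof}

\subsection{Hypergraph entropy}
Let $\bx$ be a fractional Steiner system of $G$, extended by $0$ to all $k$-sets, and write $\hat\bx=D\bx$. With expectations taken over a uniformly random $k$-set, we have $\ex[\hat\bx]=1$ and
\begin{equation}\label{eq:I}
h(\bx)=m\log D-mI(\bx),\qquad\text{where }I(\bx)=\ex[\hat\bx\log\hat\bx].
\end{equation}
If $G$ has $\alpha\binom nk$ edges, then Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\log(1/\alpha)\le I(\bx)\le\log\ex[\hat\bx^2].
\end{equation}
As in~\cite{JX}, we call $\bx$ \emph{$b$-normal} if $1/b\le\hat\bx_e\le b$ for all $e\in G$.

\subsection{Flexible families}
Let $\Gamma$ be an $r$-graph on $V$. A family $\cH$ of $q$-sets is \emph{$\lambda$-flexible on $\Gamma$} if every function $u$ supported on $\Gamma$ with $|u|\le1$ equals $\partial x$ for some real function $x$ supported on $\cH$ with $|x|\le\lambda$. We omit ``on $\Gamma$'' when $\Gamma$ is complete. The next two lemmas are a version of the regularity boosting in~\cite{GKLO}.

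\begin{lemma}\label{lem:complete}
If $q>r$ and $n\ge q+r$, then $K_n^{(q)}$ is $\lambda$-flexible for $\lambda=\binom{q+r}r^2/\binom{n-r}{q-r}$.
\end{lemma}

\begin{proof}
Inside a $(q+r)$-set $S$, identify each $q$-set with its complement. Then $\partial$ becomes the adjacency matrix of the Kneser graph on the $r$-subsets of $S$. Its eigenvalues $(-1)^j\binom{q-j}{r-j}$, $0\le j\le r$, are nonzero integers, so the entries of its inverse lie in $[-1,1]$. Hence for every $r$-set $f\subseteq S$ there is a function $x^{f,S}$ on the $q$-subsets of $S$ with $|x^{f,S}|\le1$ and $\partial x^{f,S}=\{f\}$.

The function $x=\binom{n-r}q^{-1}\sum_{f\subseteq S}u(f)x^{f,S}$, where the sum is over all pairs $(f,S)$, satisfies $\partial x=u$ and
$$|x|\le\frac{\binom{n-q}r\binom{q+r}r}{\binom{n-r}q}=\frac{\binom qr\binom{q+r}r}{\binom{n-r}{q-r}}\le\lambda.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:restrict}
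Let $\cH$ be $\lambda$-flexible, and let $\cH'\subseteq\cH$ be such that all $r$-subsets of members of $\cH'$ lie in $\Gamma$. If every $f\in\Gamma$ lies in at most $1/(2\lambda)$ members of $\cH\setminus\cH'$, then $\cH'$ is $2\lambda$-flexible on $\Gamma$.
\end{lemma}

\begin{proof}
Given $u$, solve $\partial x=u$ on $\cH$ and let $x'$ be the restriction of $x$ to $\cH'$. Then $u-\partial x'$ is supported on $\Gamma$ and bounded by $1/2$. Repeat with this remainder and sum the geometric series.
\end{proof}

\subsection{Probabilistic tools}
We use the Chernoff, Azuma and bounded differences inequalities, as well as Freedman's inequality.

\begin{lemma}[\cite{Free}]\label{lem:freedman}
Let $(M_i)$ be a martingale with $M_0=0$. Suppose that its increments are at most $c$ in absolute value and that their conditional variances sum to at most $v$. Then $\pr[\max_i|M_i|\ge a]\le2\exp\big(-a^2/(2v+2ac)\big)$ for all $a>0$.
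\end{lemma}

\section{Boosters}\label{sec:boosters}

Let $k>r\ge0$. A \emph{$(k,r)$-booster} consists of a $k$-graph $F$, a $k$-set $Q\subseteq V(F)$ of \emph{roots}, and families $\cB^+,\cB^-\subseteq F$ with the following properties. Here $\ell=|V(F)|-k$.
\begin{enumerate}[label=(B\arabic*)]
\item $\partial_r\cB^+=\partial_r\cB^-+\partial_r\{Q\}\le1$.
\item Every member of $\cB^+$ shares at most $r$ vertices with every member of $\cB^-\cup\{Q\}$.
\item Every edge of $F$ lies in a complete $k$-partite subgraph of $F$ that has a non-root vertex in each class.
\item For every $\delta>1-2^{-r}$ there is $\zeta>0$ such that, for large $n$ and every $(n,k,r,\delta)$-graph $G$, every injection $Q\to V(G)$ extends to at least $\zeta n^\ell$ embeddings of $F$ into $G$.
\end{enumerate}
The image of $Q$ need not be an edge of $G$. Properties (B2) and (B3) only serve the induction. Attaching gadgets to the cliques of an absorber is an idea from~\cite{DP}. The polynomial construction at the end of the next proof is the basic clique exchange; compare~\cite{Kee3}.

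\begin{lemma}\label{lem:booster}
A $(k,r)$-booster exists for all $k>r\ge0$.
\end{lemma}

\begin{proof}
For $r=0$, let $F=\cB^+$ be a single edge disjoint from $Q$, and let $\cB^-=\emptyset$. Now let $r\ge1$, and assume that a $(k-1,r-1)$-booster exists. For a vertex $v$ and a family $\cA$, write $v\cA=\{A\cup\{v\}:A\in\cA\}$.

\emph{Step 1: replacing the roots one at a time.}
Let $Q=\{v_1,\dots,v_k\}$, take new vertices $v_1',\dots,v_k'$, and put $Q_i=\{v_1',\dots,v_i',v_{i+1},\dots,v_k\}$ for $0\le i\le k$. For each $i\in[k]$ take a copy $(F_i,\cA_i^+,\cA_i^-)$ of the $(k-1,r-1)$-booster with root set $R_i=Q_{i-1}\cap Q_i$, all of whose other vertices are new. Define
$$F=\{Q_k\}\cup\bigcup_{i\in[k]}(v_iF_i\cup v_i'F_i),\qquad \cP_i=v_i\cA_i^+\cup v_i'\cA_i^-,\qquad \cN_i=v_i\cA_i^-\cup v_i'\cA_i^+,$$
and let $\cB^+=\{Q_k\}\cup\bigcup_i\cP_i$ and $\cB^-=\bigcup_i\cN_i$.

We check (B1). We have
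$$\partial_r\cP_i+\partial_r\{Q_i\}=\partial_r\cN_i+\partial_r\{Q_{i-1}\}.$$
Indeed, on $r$-sets containing $v_i$ or $v_i'$ this follows from (B1) for $F_i$, and on all other $r$-sets both sides equal $\partial_r\cA_i^++\partial_r\cA_i^-+\partial_r\{R_i\}$. Summing over $i$ gives the equality in (B1).

By (B1) and (B2) for $F_i$, two members of $\cP_i\cup\{Q_i\}=v_i\cA_i^+\cup v_i'(\cA_i^-\cup\{R_i\})$ share at most $r-1$ vertices. So $\cP_i$ is a packing and covers no $r$-subset of $Q_i$. Hence an $r$-set $f$ covered by $\cP_i$ either contains a non-root vertex of $F_i$ or satisfies $v_i\in f\subseteq Q_{i-1}$. In both cases $f$ determines $i$, and $f\not\subseteq Q_k$. Thus $\cB^+$ is a packing.

Property (B3) is clear for $Q_k$. For the other edges, add the class $\{v_i,v_i'\}$ to the $(k-1)$-partite subgraph provided by $F_i$.

For (B4), map $Q_k$ to an edge of $G$ that avoids the image of $Q$. There are $\Omega(n^k)$ choices. For each $i$, consider the common link of the images of $v_i$ and $v_i'$. It is an $(n-2,k-1,r-1,2\delta-1-o(1))$-graph, and $2\delta-1>1-2^{-(r-1)}$. So (B4) for $F_i$ applies to it. Altogether we obtain $\Omega(n^\ell)$ maps, and only $O(n^{\ell-1})$ of them fail to be injective.

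\emph{Step 2: obtaining \textup{(B2)}.}
To \emph{clone} a non-root vertex $u$ is to add a non-root vertex $u'$ and the edges $(e\setminus\{u\})\cup\{u'\}$ for all edges $e\ni u$. This preserves (B3). It preserves (B4) by the Cauchy--Schwarz inequality, applied to the number of choices for $u$ given the images of all other vertices.

Fix a prime $q\ge k$ and consider $B\in\cB^+$. By (B3) and cloning, we may extend $B$ to a complete $k$-partite subgraph with classes of size $q$ whose vertices outside $B$ are new. Identify each class with $\bF_q$, so that $B=(0,\dots,0)$. Let $\cE_B^0$ and $\cE_B^1$ consist of the edges $(g(1),\dots,g(k))$, where $g$ ranges over the polynomials of degree less than $r$ and over the monic polynomials of degree $r$, respectively. Each of the two families covers every partite $r$-set exactly once. Moreover $B\in\cE_B^0$, and members of different families share at most $r$ vertices.

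For every $B\in\cB^+$, replace $B$ by $\cE_B^1$ in $\cB^+$ and add $\cE_B^0\setminus\{B\}$ to $\cB^-$. This keeps (B1), since each additional $r$-set contains a vertex that is private to $B$. A member of $\cE_B^1$ meets each member of $\cE_B^0$ in at most $r$ vertices. It meets any other member of $\cB^-\cup\{Q\}$ inside $B$, and hence also in at most $r$ vertices. So (B2) holds.
\end{proof}

\begin{cor}\label{cor:flexible}
For $\delta>1-2^{-r}$ there is $C$ such that, for large $n$, every $(n,k,r,\delta)$-graph $G$ is $(C/D)$-flexible.
\end{cor}

\begin{proof}
Given $u$ with $|u|\le1$, Lemma~\ref{lem:complete} yields a function $x$ on all $k$-sets with $\partial x=u$ and $|x|=O(1/D)$. For each $k$-set $Q$, let $z^Q$ be the average of the image of $\cB^+-\cB^-$ over all embeddings of the booster with root set $Q$. Then $z^Q$ is supported on $G$ and $\partial z^Q=\partial\{Q\}$.

A given edge of $G$ is the image of an edge of $F$ in $O(n^\ell)$ embeddings in total, while each $Q$ has at least $\zeta n^\ell$ embeddings. So $z=\sum_Qx_Qz^Q$ satisfies $\partial z=u$ and $|z|=O(1/D)$.
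\end{proof}

\section{The entropy of Dirac hypergraphs}\label{sec:entropy}

In this section $\Omega$ is a finite set, and expectations, inner products and norms refer to the uniform probability measure on powers of $\Omega$. For a function $\varphi$ on $\Omega^s$, let $E_i\varphi$ be its average over the $i$-th coordinate. A function is \emph{symmetric} if it is invariant under permutations of the coordinates. For $x\in\Omega^s$, let $x_{-i}$ be $x$ with its $i$-th coordinate deleted. For a symmetric function $y$ on $\Omega^{s-1}$, put
$$\bar y(x)=\frac1s\sum_{i=1}^sy(x_{-i}).$$
If $\varphi$ is symmetric, then $\langle\varphi,\bar y\rangle=\langle E_s\varphi,y\rangle$.

\subsection{An inequality for symmetric functions}
Let $\rho(a)=\max_{|c|\le1}(2ac-c^2)$. Thus $\rho(a)=a^2$ for $|a|\le1$, and $\rho(a)=2|a|-1$ otherwise.

\begin{lemma}\label{lem:huber}
Let $(s,w)$ be $(2,2)$, $(3,4)$ or $(4,7)$. Then $\ex[\rho(y)]\le w\,\ex[\rho(\bar y)]$ for every symmetric $y:\Omega^{s-1}\to\bR$.
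\end{lemma}

\begin{proof}
Let $\psi$ be the odd function with $\psi'(u)=\max\{1,|u|\}$. It is a bijection of $\bR$, and $\rho(\psi(u))=u^2$. For $x\in\Omega^s$ put $u_i=\psi^{-1}(y(x_{-i}))$. Let $\mu$ and $\nu$ be the mean and the variance of the numbers $u_1,\dots,u_s$. Let $c=0,\frac18,\frac17$ for $s=2,3,4$, respectively. We claim that, for every $x$,
\begin{equation}\label{eq:pointwise}
\rho(\bar y(x))\ge\mu^2-c\nu .
\end{equation}

This implies the lemma. Indeed, let $i\ne j$. Given all coordinates other than $x_i$ and $x_j$, the variables $u_i$ and $u_j$ are independent and, by symmetry, identically distributed. So $\ex[u_iu_j]\ge0$, and therefore $\ex[\mu^2]\ge\frac1s\ex[\rho(y)]$. As $\ex[\nu]=\ex[\rho(y)]-\ex[\mu^2]$, we obtain
$$\ex[\rho(\bar y)]\ge\Big(\frac{1+c}s-c\Big)\ex[\rho(y)]=\frac1w\ex[\rho(y)].$$

To prove~\eqref{eq:pointwise}, we may assume that $\mu\ge0$, $\nu>0$ and $\mu^2>c\nu$. Write $\nu=(s-1)\sigma^2$ with $\sigma>0$, and put $a=\mu-(s-1)\sigma$ and $b=\mu+\sigma$. By the Cauchy--Schwarz inequality $(u_i-\mu)^2\le(s-1)\nu$, so $u_i\ge a$ for all $i$.

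Let $P$ be the polynomial of degree at most $2$ with $P(a)=\psi(a)$, $P(b)=\psi(b)$ and $P'(b)=\psi'(b)$. The function $(\psi-P)'$ is convex, and it vanishes at $b$ and at some point of $(a,b)$. It follows that $\psi\ge P$ on $[a,\infty)$. The distribution with mass $\frac1s$ at $a$ and mass $\frac{s-1}s$ at $b$ has mean $\mu$ and variance $\nu$. Hence
$$\bar y(x)\ge\frac1s\sum_iP(u_i)=\frac{\psi(a)+(s-1)\psi(b)}s=\psi(\mu)+\frac{s-1}s\int_0^\sigma\big(\psi'(\mu+v)-\psi'(\mu-(s-1)v)\big)\,dv .$$
Since $\psi'(u)$ is a nondecreasing $1$-Lipschitz function of $|u|$, the integrand is at least $-((s-2)v-2\mu)_+$.

For $s\in\{3,4\}$ the assumption $\mu^2>c\nu$ gives $\sigma<2\mu$. So for $s\in\{2,3\}$ the integrand is nonnegative, and $\rho(\bar y(x))\ge\rho(\psi(\mu))=\mu^2$. For $s=4$ we get
$$\bar y(x)\ge\psi(\mu)-\tfrac34(\sigma-\mu)_+^2\ge\psi(\mu)-\tfrac3{16}\sigma^2 .$$
As $\rho$ is $2$-Lipschitz and increasing on $[0,\infty)$, this yields $\rho(\bar y(x))\ge\mu^2-\frac38\sigma^2\ge\mu^2-\frac17\nu$.
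\end{proof}

\subsection{Functions with prescribed averages}
The induction step in the next proof is the usual slicing argument for complete multipartite complexes; see~\cite{DK}. Started at $s=1$, it would give the constant $2^s-1$.

\begin{lemma}\label{lem:extension}
Let $s\ge2$ and let $g:\Omega^{s-1}\to[-1,1]$ be symmetric. Then there is a symmetric $\varphi:\Omega^s\to\bR$ with
$$E_s\varphi=g,\qquad \|\varphi\|_\infty\le2^{s-1},\qquad\|\varphi\|_2^2\le2^{s-1}\|g\|_2^2 .$$
\end{lemma}

\begin{proof}
We prove this with $w_s$ in place of $2^{s-1}$, where $w_2=2$, $w_3=4$, and $w_s=2^{s-1}-1$ for $s\ge4$.

Suppose first that $s\le4$, and write $w=w_s$. Let $\varphi$ range over the symmetric functions with $|\varphi|\le w$, and $y$ over all symmetric functions on $\Omega^{s-1}$. By the minimax theorem, the definition of $\rho$ and Lemma~\ref{lem:huber},
\begin{align*}
\min_\varphi\sup_y\Big(\tfrac1w\|\varphi\|_2^2+2\langle g-E_s\varphi,y\rangle\Big)&=\sup_y\big(2\langle g,y\rangle-w\,\ex[\rho(\bar y)]\big)\\
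&\le\sup_y\ex[2gy-\rho(y)]\le\|g\|_2^2 .
\end{align*}
For a minimiser $\varphi$ the supremum is finite. So $E_s\varphi=g$ and $\|\varphi\|_2^2\le w\|g\|_2^2$.

Now let $s\ge5$. For $a\in\Omega$, let $\varphi_a:\Omega^{s-1}\to\bR$ be the function given by induction for $g(\cdot,a)$. For $x\in\Omega^{s-1}$ put
$$\varphi(x,a)=\big(\varphi_a(x)-\ex_{a'}[\varphi_{a'}(x)]\big)+g(x).$$
Then $E_s\varphi=g$. For $i<s$, the symmetry of $g$ shows that averaging over $x_i$ gives $g(x_{-i},a)$. Clearly $|\varphi|\le2w_{s-1}+1=w_s$. The two summands are orthogonal, so $\|\varphi\|_2^2\le(w_{s-1}+1)\|g\|_2^2$. Averaging $\varphi$ over all permutations of the coordinates gives the required symmetric function.
\end{proof}

\begin{lemma}\label{lem:fixedpoint}
Let $s\ge2$, $0<\delta<1$ and $\lambda=2^{s-1}(1-\delta)<1$. Let $W:\Omega^s\to\{0,1\}$ be symmetric with $E_sW\ge\delta$. Then there is a symmetric function $z$ with $E_sz=1$, $(1-\lambda)W\le z\le4W$ and
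$$\ex[z^2]\le\frac1\delta-\frac{(1-\lambda)(\ex[W]-\delta)}{\delta^2}.$$
\end{lemma}

\begin{proof}
Put $\eta=1-\delta$, $U=1-W$ and $\xi=E_sW-\delta\ge0$. Thus $E_sU+\xi=\eta$. For a symmetric $\varphi$ with $|\varphi|\le\lambda$, let $g=(E_s(U\varphi)-\xi)/\eta$. At every point, $g$ is a convex combination of $-1$ and values of $\varphi$. Therefore $|g|\le1$ and $g^2\le(E_s(U\varphi^2)+\xi)/\eta$.

Apply Lemma~\ref{lem:extension} to $g$ and multiply the result by $\eta$. This gives a symmetric $\varphi'$ with
$$|\varphi'|\le\lambda,\qquad E_s\varphi'=E_s(U\varphi)-\xi,\qquad\ex[\varphi'^2]\le\lambda\big(\ex[U\varphi^2]+\ex[\xi]\big).$$
The set of all such $\varphi'$ is nonempty and convex, and the correspondence has a closed graph. By Kakutani's fixed point theorem, we can choose $\varphi$ so that $\varphi'=\varphi$ is a solution. Then $E_s(W\varphi)=-\xi$ and $\ex[W\varphi^2]\le\lambda\ex[\xi]$.

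Let $z=W(1+\varphi)/\delta$. Then $E_sz=(\delta+\xi-\xi)/\delta=1$, and the pointwise bounds hold as $1/2<\delta<1$. Finally,
$$\delta^2\ex[z^2]=\delta+\ex[\xi]-2\ex[\xi]+\ex[W\varphi^2]\le\delta-(1-\lambda)\ex[\xi].\qedhere$$
\end{proof}

\subsection{The entropy bound}

\begin{theorem}\label{thm:hbound}
Let $r,k,d,\delta,c$ be as in Theorem~\ref{thm:count}. For large $n$, every $(n,k,d,\delta)$-graph $G$ with $\alpha\binom nk$ edges has a fractional Steiner system, and
$$h_r(G)\ge m\log D+m\log\big(\delta+c(\alpha-\delta)\big)-O(m/n).$$
\end{theorem}

\begin{proof}
Let $j=k-d$. The hypothesis on $d$ says that $l=k-(r+1)j\ge0$. Put $\Omega=V^j$, and view $V^k$ as $\Omega^{r+1}\times V^l$. Define $W:V^k\to\{0,1\}$ to be $0$ exactly on the tuples of distinct vertices that do not form an edge. For each $a\in V^l$, the function $W(\cdot,a)$ is symmetric on $\Omega^{r+1}$. The degree condition gives $E_{r+1}W(\cdot,a)\ge\delta$. Let $z(\cdot,a)$ be the function from Lemma~\ref{lem:fixedpoint} with $s=r+1$, where $1-\lambda=c$.

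Any $r$ of the $k$ coordinates miss one of the $r+1$ groups. So if we fix $r$ coordinates, then the average of $z$ over the others is $1$. Moreover $cW\le z\le4W$, and since $\ex[W]=\alpha+O(1/n)$,
$$\ex[z^2]\le\frac1\delta-\frac{c(\alpha-\delta)}{\delta^2}+O(1/n)\le\frac1{\delta+c(\alpha-\delta)}+O(1/n).$$
These properties survive averaging $z$ over all permutations of the $k$ coordinates. We may therefore regard $z$ as a function on $k$-sets.

Given $r$ distinct entries, only an $O(1/n)$ proportion of the tuples have a repeated entry. Thus $z/D$ is supported on $G$ and satisfies $\partial(z/D)=1\pm O(1/n)$. By Corollary~\ref{cor:flexible}, we can change $z$ by $O(1/n)$ on each edge so that $\partial(z/D)=1$. The values stay positive because $z\ge c$ on $G$. The bound now follows from~\eqref{eq:I} and~\eqref{eq:jensen}.
\end{proof}

\section{Normal fractional Steiner systems}\label{sec:normal}

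In this section $1\le r\le d<k$ and $\delta>\max\{1-2^{-r},\theta_d^*(k,r)\}$ are fixed, and $G$ is an $(n,k,d,\delta)$-graph with $n$ large. We first find one normal system by passing to random subsets of bounded size, as in~\cite{FK}.

\begin{lemma}\label{lem:normal}
There is $b_0=b_0(k,d,r,\delta)$ such that $G$ has a $b_0$-normal fractional Steiner system.
\end{lemma}

\begin{proof}
Fix $\delta'$ with $\theta_d^*(k,r)<\delta'<\delta$, and a large admissible constant $N$. Call an $N$-set \emph{good} if it induces an $(N,k,d,\delta')$-graph. Every good set induces a $k$-graph with a fractional Steiner system.

Fix an $r$-set $f$ and extend it to a uniformly random sequence of $N$ distinct vertices. Condition on the vertices in $d$ given positions. Their degree in the induced subgraph has mean at least $(\delta-O(1/N))\binom{N-d}{k-d}$, and exchanging one vertex changes it by $O(N^{k-d-1})$. By Azuma's inequality and a union bound, the $N$-set fails to be good with probability at most $\binom Nd\exp(-\Omega(N))$. For large $N$ this is at most $1/(4w)$, where $w=\binom{N+r}r^2$.

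Put $D'=\binom{n-r}{N-r}$. By Lemmas~\ref{lem:complete} and~\ref{lem:restrict}, the family of good sets is $(2w/D')$-flexible. Let $x$ give weight $1/D'$ to every good set, and let $u=1-\partial G/(4wD)$. Both $\partial x$ and $u$ take values in $[1-\frac1{4w},1]$. So there is a weighting $x'$ of the good sets with $\partial x'=u$ and $|x'-x|\le1/(2D')$.

Replace each good set $S$ by $x'_S$ times a fractional Steiner system of $G[S]$, and add $1/(4wD)$ to every edge. The result is a fractional Steiner system of $G$. An edge lies in at most $\binom{n-k}{N-k}=\binom{N-r}{k-r}D'/D$ good sets, so all weights are of order $1/D$.
\end{proof}

For $r=1$ the next lemma is due to Kwan, Safavi and Wang~\cite{KSW}, who shift weight along small configurations. We argue in the dual instead.

\begin{lemma}\label{lem:nearopt}
For every $\eps>0$ there is $b$, independent of $G$ and $n$, such that $G$ has a $b$-normal fractional Steiner system $\bx$ with $h(\bx)\ge h_r(G)-\eps m$.
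\end{lemma}

\begin{proof}
Assume $\eps<1$. In this proof implicit constants do not depend on $\eps$, so an error of $O(\eps m)$ is enough. Let $\bz$ be given by Lemma~\ref{lem:normal}. Put
$$M_1=1,\qquad M_{i+1}=\exp(\kappa M_i)/\eps^2,\qquad J=\lceil1/\eps\rceil,\qquad L=2b_0\exp(\kappa M_{2J+1}).$$
Let $\bx$ minimise $I$ among the fractional Steiner systems with $\hat\bx\le L$. We show that $I(\bx)\le I(\bx^*)+O(\eps)$ for every fractional Steiner system $\bx^*$ of $G$. Then $(1-\eps)\bx+\eps\bz$ is as required, by~\eqref{eq:I} and the convexity of $I$.

For a function $y$ on $r$-sets and a $k$-set $e$, let $t_e=\sum_{f\subseteq e}y_f$. Write $\ex_G[\phi]=\ex[\phi\,1_G]$ for a function $\phi$ on $k$-sets. Note that $\ex_G[\hat\bx't]=\ex[t]$ for every fractional Steiner system $\bx'$ of $G$.

Since $\bz$ is feasible and positive on $G$, and $a\log a$ has slope $-\infty$ at $0$, the minimiser $\bx$ is positive on $G$. By the Karush--Kuhn--Tucker conditions, there is $y$ such that
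$$t=\log\hat\bx+\lambda\quad\text{on }G,$$
where $\lambda\ge0$, and $\lambda_e=0$ unless $\hat\bx_e=L$.

\emph{Step 1: the multipliers are bounded in $L^1$.}
We have $\ex[t]=\ex_G[\hat\bx t]=I(\bx)+L\,\ex_G[\lambda]$. As $t_+\le\hat\bx+\lambda$ on $G$, we also have
$$\ex[t]=\ex_G[\hat\bz t]\le b_0(1+\ex_G[\lambda])-\ex_G[t_-]/b_0 .$$
Since $I(\bx)\ge0$, it follows that $\ex_G[\lambda]\le2b_0/L=O(\eps)$ and $\ex_G[|t|]=O(1)$. By Corollary~\ref{cor:flexible}, there is a function $x$ on $G$ with $\partial x=\sgn y$ and $|x|=O(1/D)$. Thus $\sum_f|y_f|=\sum_ex_et_e=O(m)$. In other words $\ex[|y|]=O(1)$, where the expectation is over a uniformly random $r$-set.

\emph{Step 2: truncation.}
By the pigeonhole principle, there is an odd $i<2J$ such that $M=M_i$, $M'=M_{i+1}$ and $M''=M_{i+2}$ satisfy $\ex[y\,1_{M<y\le M''}]=O(\eps)$. Let $y'=\max\{-M',\min\{y,M\}\}$, and define $t'$ from $y'$. As $a\log a\ge a\tau+a-\exp(\tau)$ for all $a\ge0$ and all real $\tau$,
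\begin{equation}\label{eq:weakdual}
I(\bx^*)\ge\ex[t']+1-\ex_G[\exp(t')].
\end{equation}

Always $t'\le\kappa M\le\log L$. If an edge $e$ contains no $f$ with $y_f<-M'$, then also $t'_e\le t_e$, and hence $\exp(t'_e)\le\hat\bx_e$. By Markov's inequality, the remaining edges make up an $O(1/M')$ proportion of all $k$-sets. So
$$\ex_G[\exp(t')]\le1+O(\exp(\kappa M)/M')=1+O(\eps).$$

Next, $\ex[t]-\ex[t']=\ex_G[\hat\bz(t-t')]\le b_0\,\ex_G[(t-t')_+]$. The edges containing no $f$ with $y_f>M''$ contribute $O(\eps)$ to the last expectation, by the choice of $i$. The remaining edges make up an $O(1/M'')$ proportion of all $k$-sets, and on them $t-t'\le\lambda+\sqrt{\hat\bx}+\kappa M'$. By the Cauchy--Schwarz inequality, they contribute at most
$$\ex_G[\lambda]+O(1/\sqrt{M''})+O(M'/M'')=O(\eps).$$
Now~\eqref{eq:weakdual} gives $I(\bx^*)\ge\ex[t]-O(\eps)\ge I(\bx)-O(\eps)$.
\end{proof}

\section{Probabilistic properties of random packings}\label{sec:random}

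From now on let $\gamma=(\log n)^{-8\kappa}$. Counting by a random greedy process goes back to~\cite{CK2} and was used in~\cite{Kee2,KSW}. We give the analysis in full, because we need both weights and a bound on the maximum degree of the uncovered part.

\begin{lemma}\label{lem:greedy}
Fix $b\ge1$. Let $\Gamma$ be an $r$-graph on $V$ whose complement has maximum degree $o(n)$. Let $\cH$ be a family of cliques of $\Gamma$, and let $\bx:\cH\to[\frac1{bD},\frac bD]$ satisfy $\partial\bx=\Gamma$. Then at least $\exp(h(\bx)-(\kappa-1)m-o(m))$ packings $\cM\subseteq\cH$ satisfy $\Delta(\Gamma\setminus\partial\cM)\le2\gamma n$.
\end{lemma}

\begin{proof}
Let $m_0=|\Gamma|/\kappa=\sum_e\bx_e=(1-o(1))m$ and $J=\lfloor(1-\gamma)m_0\rfloor$. For $0\le j\le J$ put
$$p_j=1-j/m_0\ge\gamma,\qquad\eps_j=2n^{-1/3}p_j^{-10\kappa}=n^{-1/3+o(1)} .$$
Start with $\Gamma_0=\Gamma$. In step $j$, for $0\le j<J$, call $e\in\cH$ \emph{available} if it is a clique of $\Gamma_j$, and let $Z_j$ be the total weight of the available sets. Choose an available $e$ with probability $\bx_e/Z_j$, and delete its $r$-subsets to obtain $\Gamma_{j+1}$. Let $\cM$ be the packing formed by the chosen sets.

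\emph{Step 1: the process succeeds.}
We track variables of the form $Y_j=\sum_Sw_S1_{S\subseteq\Gamma_j}$, where $S$ ranges over some $s$-element subsets of $\Gamma$. They are of two kinds.
\begin{enumerate}[label=(\roman*)]
\item For $f\in\Gamma$, take the sets $S=\binom er\setminus\{f\}$ with $f\subseteq e\in\cH$, with weights $\bx_e$. Here $s=\kappa-1$.
\item For an $(r-1)$-set $T$, take the sets $S=\{f\}$ with $T\subseteq f\in\Gamma$, with equal weights summing to $1$. Here $s=1$.
\end{enumerate}
In both cases $Y_0=1$, and the sets $S$ containing any one $r$-set have total weight $O(1/n)$. We stop the process as soon as
\begin{equation}\label{eq:track}
Y_j=(1\pm\eps_j)p_j^s
\end{equation}
fails for one of these variables. The process \emph{succeeds} if~\eqref{eq:track} holds for all $j\le J$. In that case $\Delta(\Gamma_J)\le2\gamma n$ by~(ii).

Suppose the process has not stopped at time $j$. By~(i), the available sets through any $f\in\Gamma_j$ have total weight $(1\pm\eps_j)p_j^{\kappa-1}$. As $|\Gamma_j|=\kappa m_0p_j$, we get $Z_j=(1\pm\eps_j)m_0p_j^\kappa$. The sets through two given $r$-sets have total weight $O(1/n)$. Hence any $S\subseteq\Gamma_j$ of size $s\le\kappa$ loses an element in step $j$ with probability
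\begin{equation}\label{eq:hit}
\frac{s(1\pm3\eps_j)}{m_0p_j}.
\end{equation}
Also $p_{j+1}^s/p_j^s=1-s(1\pm\eps_j)/(m_0p_j)$. So the conditional expected change of $Y_j/p_j^s$ is at most $5\kappa\eps_j/(m_0p_j)$ in absolute value. Up to time $j$ these drifts sum to at most
$$10\kappa n^{-1/3}\int_{p_j}^1p^{-10\kappa-1}\,dp\le\eps_j/2 .$$

In one step $Y_j$ decreases by $O(1/n)$, and by $O(1/(\gamma m_0))$ in expectation. So the martingale part of $Y_j/p_j^s$ has increments at most $n^{-1+o(1)}$, and its conditional variances sum to at most $n^{-1+o(1)}$. By Lemma~\ref{lem:freedman}, it stays below $n^{-1/3}\le\eps_j/2$ in absolute value, except with probability $\exp(-n^{1/4})$. There are $O(n^r)$ variables, so the process succeeds with probability $1-o(1)$.

\emph{Step 2: counting the outcomes.}
In a successful run,
$$\prod_{j<J}Z_j\ge\exp(-o(m))\prod_{j<J}(m_0-j)\prod_{j<J}p_j^{\kappa-1}\ge J!\,\exp(-(\kappa-1)m-o(m)),$$
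because $\sum_{j<J}\log p_j\ge m_0\int_0^1\log p\,dp=-m_0$. A given packing $\cM_0$ can arise in at most $J!$ orders. Hence
$$\pr[\cM=\cM_0\mid\text{success}]\le\exp((\kappa-1)m+o(m))\prod_{e\in\cM_0}\bx_e .$$
Let $\pi_e=\pr[e\in\cM\mid\text{success}]$. The logarithm of the number of successful outcomes is at least the Shannon entropy of $\cM$ given success. It is therefore at least
$$\sum_e\pi_e\log\frac1{\bx_e}-(\kappa-1)m-o(m).$$

By~\eqref{eq:hit} with $s=\kappa$, the probability that the process has not stopped and $e$ is available at time $j$ is at most $(1+o(1))p_j^\kappa$. So $e$ is chosen in step $j$ with probability at most $(1+o(1))\bx_e/m_0$, and $\pi_e\le(1+o(1))\bx_e$. Since $\sum_e\pi_e=J$, it follows that $\sum_e|\pi_e-\bx_e|=o(m)$. Finally $\log(1/\bx_e)=\log D\pm\log b$, and so
$$\sum_e\pi_e\log\frac1{\bx_e}\ge h(\bx)-(m_0-J)\log D-o(m)=h(\bx)-o(m).\qedhere$$
\end{proof}

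\section{Counting Steiner systems}\label{sec:counting}

\subsection{Absorbing large packings}
The following is the Refined Omni-Absorber Theorem of Delcourt and Postle, in the case of a complete host.

\begin{theorem}[\cite{DP}]\label{thm:omni}
For all $k>r\ge1$ there is $C$ such that the following holds for large $n$. Let $X$ be an $r$-graph on $n$ vertices with $\Delta(X)\le n/C$. Then there are an $r$-graph $A$ on the same vertices, edge-disjoint from $X$, and a family $\cF$ of cliques of $X\cup A$ such that
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\Delta(A)\le C\max\{\Delta(X),n^{1-1/r}\log n\}$;
\item every $r$-set lies in at most $C$ members of $\cF$;
\item for every divisible $L\subseteq X$ there is a packing $\cQ\subseteq\cF$ with $\partial\cQ=L\cup A$.
\end{enumerate}
\end{theorem}

We also need a standard way of embedding many rooted gadgets.

\begin{lemma}\label{lem:embed}
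Let $\Theta$ be a fixed $r$-graph with a set $R$ of at least $r$ roots, $\ell$ other vertices, and no edge inside $R$. There is $c_0>0$ such that the following holds for large $n$ whenever $\zeta\le1$ and $n^{-1/2}\le\beta\le c_0\zeta^2$.

Let $Y$ be an $r$-graph on $V$ with $\Delta(Y)\le\beta n$. Let $\phi_1,\phi_2,\dots$ be injections $R\to V$ such that every $(r-1)$-set lies in the image of at most $\beta n$ of them. Suppose each $\phi_i$ comes with at least $\zeta n^\ell$ permitted extensions to an injection $V(\Theta)\to V$. Then we can choose a permitted extension for each $i$ so that the images of $\Theta$ are edge-disjoint from each other and from $Y$, and their union has maximum degree at most $\sqrt\beta n$.
\end{lemma}

\begin{proof}
We treat the $\phi_i$ in turn, and stop if the union of the images so far has maximum degree greater than $\sqrt\beta n$. Every edge of $\Theta$ has a non-root vertex. So only $O(\sqrt\beta n^\ell)\le\zeta n^\ell/2$ extensions of $\phi_i$ use an edge of $Y$ or of an earlier image. Choose one of the other permitted extensions uniformly at random.

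Fix an $(r-1)$-set $T$. If $|T\cap\phi_i(R)|=j$, then the $i$-th image contains $T$ with conditional probability $O(\zeta^{-1}n^{-(r-1-j)})$, and it adds $O(1)$ to the degree of $T$. There are $O(\beta n^{r-j})$ such indices $i$. So the conditional expected increments of the degree of $T$ sum to $O(\beta n/\zeta)\le\sqrt\beta n/2$. By Lemma~\ref{lem:freedman}, this degree exceeds $\sqrt\beta n$ with probability $\exp(-\Omega(\sqrt\beta n))$. A union bound over $T$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $\delta>1-2^{-r}$, let $n$ be large and admissible, and let $G$ be an $(n,k,r,\delta)$-graph. Then there is an $r$-graph $\Gamma$ on $V$, whose complement has maximum degree $O(n/\log^2n)$, with the following property. Every packing $\cM\subseteq G$ of cliques of $\Gamma$ with $\Delta(\Gamma\setminus\partial\cM)\le2\gamma n$ extends to a Steiner system of $G$ in which no further block is a clique of $\Gamma$.
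\end{lemma}

\begin{proof}
Let $p=(\log n)^{-4}$, so that $\gamma=p^{2\kappa}$. Let $X$ contain each $r$-set independently with probability $p$. For an $r$-set $f$, let $N_f$ be the number of edges $e\supseteq f$ of $G$ whose other $r$-subsets all lie in $X$. Then $\ex[N_f]\ge\delta p^{\kappa-1}D$. For each $j\ge1$ there are $O(n^j)$ sets $f'$ with $|f'\setminus f|=j$, and each of them affects $N_f$ by $O(D/n^j)$. So the squares of these effects sum to $O(D^2/n)$. By the bounded differences and Chernoff inequalities, we can fix $X$ with $\Delta(X)\le2pn$ and $N_f\ge p^{\kappa-1}D/4$ for all $f$.

Let $A$ and $\cF$ be given by Theorem~\ref{thm:omni}. Then $\Delta(X\cup A)=O(pn)$, and every $(r-1)$-set lies in $O(pn)$ members of $\cF$. Take a $(k,r)$-booster, and let $\Theta$ be the $r$-graph $\partial\cB^-$ on its vertex set. By (B1), no edge of $\Theta$ lies inside the root set. Apply Lemma~\ref{lem:embed} with $Y=X\cup A$ and $\beta=O(p)$, placing the roots on the members of $\cF$ and permitting the embeddings from (B4). For each $Q\in\cF$ we obtain packings $\cB_Q^+,\cB_Q^-\subseteq G$ with
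$$\partial\cB_Q^+=\partial\cB_Q^-+\partial\{Q\}.$$
The $r$-graphs $\partial\cB_Q^-$ are edge-disjoint from each other and from $X\cup A$, and their union $B$ satisfies $\Delta(B)=O(\sqrt pn)$. Let $\Gamma$ be the complement of $X\cup A\cup B$.

Now let $\cM$ be as in the statement. Apply Lemma~\ref{lem:embed} again, with $\Theta$ equal to $K_k^{(r)}$ minus one edge and rooted at that edge. Place the roots on the edges $f$ of $\Gamma\setminus\partial\cM$, and permit the edges of $G$ counted by $N_f$. Here $Y=\emptyset$, $\zeta=\Omega(p^{\kappa-1})$ and $\beta=2\gamma=o(\zeta^2)$. This gives a packing $\cM'\subseteq G$ that covers $\Gamma\setminus\partial\cM$ and otherwise uses only $r$-sets of $X$.

Let $L=X\setminus\partial\cM'$. The divisible $r$-graph $K_n^{(r)}$ is the disjoint union of $\partial(\cM\cup\cM')$, $A$, $B$ and $L$. The first three are divisible; for $A$ this is Theorem~\ref{thm:omni}(iii) applied to the empty graph. So $L$ is divisible, and $L\cup A=\partial\cQ$ for a packing $\cQ\subseteq\cF$. Then
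$$\cM\cup\cM'\cup\bigcup_{Q\in\cQ}\cB_Q^+\cup\bigcup_{Q\in\cF\setminus\cQ}\cB_Q^-$$
is a Steiner system of $G$. Each of its blocks outside $\cM$ contains an $r$-set of $X\cup A\cup B$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
Let $1\le r\le d<k$ and $\delta>\max\{1-2^{-r},\theta^*_d(k,r)\}$. If $n$ is admissible and $G$ is an $(n,k,d,\delta)$-graph, then
$$\log\Phi_r(G)\ge h_r(G)-(\kappa-1)m-o(m)\ge m\log D-O(m).$$
\end{lemma}

\begin{proof}
The second inequality follows from Lemma~\ref{lem:normal} and~\eqref{eq:I}. For the first, fix $\eps>0$. Take a $b$-normal $\bx$ from Lemma~\ref{lem:nearopt} and $\Gamma$ from Lemma~\ref{lem:absorb}. Let $\cH$ be the set of edges of $G$ that are cliques of $\Gamma$, and put $\beta=(\log n)^{-2}$.

Every $f\in\Gamma$ lies in $O(\beta D)$ edges of $G\setminus\cH$. So $\cH$ is $O(1/D)$-flexible on $\Gamma$, by Corollary~\ref{cor:flexible} and Lemma~\ref{lem:restrict}. For the same reason, the restriction of $\bx$ to $\cH$ gives each $f\in\Gamma$ total weight $1-O(\beta)$. Changing each weight by $O(\beta/D)$, we obtain $\bx':\cH\to[\frac1{2bD},\frac{2b}D]$ with $\partial\bx'=\Gamma$.

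The edges of $G\setminus\cH$ have total $\bx$-weight at most $\binom nr-|\Gamma|=O(\beta m)$. Hence
$$h(\bx')\ge h(\bx)-O(\beta m\log n)\ge h_r(G)-\eps m-o(m).$$
By Lemma~\ref{lem:absorb}, the packings that Lemma~\ref{lem:greedy} provides for $\bx'$ extend to Steiner systems of $G$. Each packing can be recovered from its system as the set of blocks that are cliques of $\Gamma$, so these systems are distinct. As $\eps$ was arbitrary, the lemma follows.
\end{proof}

\subsection{The upper bound}
We follow the random order argument of Linial and Luria~\cite{LL}, in a weighted form as in~\cite{CK1,Kahn}.

\begin{lemma}\label{lem:upper}
Let $G$ be a $k$-graph on $n$ vertices with $\log\Phi_r(G)\ge m\log D-O(m)$. Then $\log\Phi_r(G)\le h_r(G)-(\kappa-1)m+o(m)$.
\end{lemma}

\begin{proof}
Let $\cD$ be a uniformly random Steiner system of $G$, and let $B_f$ be its block through the $r$-set $f$. Then $\bx_e=\pr[e\in\cD]$ defines a fractional Steiner system. Give the $r$-sets independent uniform labels $\tau_f\in[0,1]$, and reveal the blocks $B_f$ in decreasing order of $\tau_f$. Say that $f$ is \emph{first} if it has the largest label among the $r$-subsets of $B_f$.

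If $f$ is not first, then $B_f$ is known when $f$ is reached. Otherwise $B_f$ is one of the edges through $f$ that share no $r$-set with a revealed block. Let $A_f\le1$ be the total $\bx$-weight of these edges. By Gibbs' inequality, the conditional Shannon entropy of $B_f$ is then at most the conditional expectation of $\log(A_f/\bx_{B_f})$. Every block has exactly one first $r$-set, so the chain rule gives
\begin{equation}\label{eq:chain}
\log\Phi_r(G)\le h(\bx)+\sum_f\ex[1_{f\text{ first}}\log A_f].
\end{equation}
In particular $h(\bx)\ge m\log D-O(m)$, that is, $I(\bx)=O(1)$. So the edges with $\hat\bx_e>\sqrt n$ have total weight $O(m/\log n)$.

Call an edge \emph{clean} if it shares at most $r$ vertices with every block of $\cD$. Only $O(mD/n)$ edges are not clean. Their total weight is therefore $O(m/\log n)+O(m/\sqrt n)=o(m)$. If $\beta_f$ denotes the weight of those among them that contain $f$, then $\sum_f\beta_f=o(m)$.

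Condition on $\cD$ and on $\tau_f=\tau$. Then $f$ is first with probability $\tau^{\kappa-1}$; condition on this too. The other $r$-subsets of a clean edge through $f$ lie in $\kappa-1$ distinct blocks different from $B_f$. All of these blocks are unrevealed with probability $\tau^{\kappa(\kappa-1)}$. So $A_f$ has conditional mean at most $\tau^{\kappa(\kappa-1)}+\beta_f$. By Jensen's inequality, the term of $f$ in~\eqref{eq:chain} is at most $\ex[\phi(\beta_f)]$, where
$$\phi(\beta)=\int_0^1\tau^{\kappa-1}\log\big(\tau^{\kappa(\kappa-1)}+\beta\big)\,d\tau .$$
The function $\phi$ is concave and continuous on $[0,\infty)$, and $\phi(0)=-(\kappa-1)/\kappa$. There are $\kappa m$ sets $f$. So the sum in~\eqref{eq:chain} is at most $\kappa m\,\phi(o(1))=-(\kappa-1)m+o(m)$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Clearly $\theta_d(k,r)\ge\theta_d^*(k,r)$, and $\theta_d(k,r)\ge1-2^{-r}$ by Proposition~\ref{prop:parity}. Lemma~\ref{lem:lower} gives the reverse inequality. If $d\ge\frac r{r+1}k$, then $\theta_d^*(k,r)\le1-2^{-r}$ by Theorem~\ref{thm:hbound}.
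\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
By Theorem~\ref{thm:threshold}, Lemma~\ref{lem:lower} applies to $G$. It gives the lower bound and verifies the hypothesis of Lemma~\ref{lem:upper}, which gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Theorem~\ref{thm:threshold}, we may apply Theorem~\ref{thm:entropy} to both $G$ and $K_n^{(k)}$. Since $h_r(K_n^{(k)})=m\log D$, we obtain
$$\log\frac{\Phi_r(G)}{\Phi_r(K_n^{(k)})}=h_r(G)-m\log D+o(m).$$
The lower bound now follows from Theorem~\ref{thm:hbound}, and the upper bound from~\eqref{eq:I} and~\eqref{eq:jensen}.
\end{proof}

\section{Conclusion}

We have shown that both theorems of Cuckler and Kahn on perfect matchings extend to designs of every dimension. Above the existence threshold, entropy determines the number of Steiner systems on the exponential scale. For $d\ge\frac r{r+1}k$, the random hypergraph has the fewest throughout this range.

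For smaller $d$, two questions remain, and by Theorems~\ref{thm:entropy} and~\ref{thm:threshold} both are now questions about fractional Steiner systems. The first is to determine $\theta_d^*(k,r)$. The second is to find the minimum of $h_r(G)$ over all $(n,k,d,\delta)$-graphs. The bound of Theorem~\ref{thm:count} cannot hold for every $d$, since Sauermann showed that it fails for $(k,r,d)=(3,1,1)$; see~\cite{FHM,KSW}. Gvozdi\'c~\cite{Gvo} has studied the range of $\delta$ in which it holds when $r=1$.

\end{document}
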